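# A Hom-Version of the Anabelian Conjecture for Proper Hyperbolic Curves over $\overline{\mathbb F}_p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every surjection between the étale fundamental groups of two proper hyperbolic curves of the same genus over $\overline{\mathbb F}_p$ is an isomorphism and arises from a unique isomorphism of schemes. No Galois action is given. This settles Yang's weak Hom-version conjecture for these curves, and it contains Tamagawa's conjecture that such a curve is determined by its fundamental group.

§0. Introduction
§1. Theta Divisors of Representations
§2. Fields of Definition and Frobenius Eigenvalues
§3. Frobenius Eigenvalues and Anabelian Geometry
§4. Convolution on Abelian Varieties

## §0. Introduction

Let $k$ be an algebraic closure of $\mathbb F_p$ and $X$ a proper hyperbolic curve over $k$, that is, a proper, smooth, connected curve of genus $g\ge2$. Write $\pi_X$ for its étale fundamental group and $\Delta_X$ for the maximal prime-to-$p$ quotient of $\pi_X$. A model $X_0$ of $X$ over a finite field $k_0$ gives an extension
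$$1\to\Delta_X\to\Pi_{X_0}\to G_{k_0}\to1 .$$
Our starting point is the following result ([ST], Theorem 3.9), which refines theorems of Tamagawa and Mochizuki.

**Theorem (Saïdi, Tamagawa).** *Let $X_0,Y_0$ be proper hyperbolic curves over finite fields. Every isomorphism $\Pi_{X_0}\simeq\Pi_{Y_0}$ is induced by a unique isomorphism between the corresponding profinite coverings, lying over an isomorphism of schemes $X_0\simeq Y_0$.*

The group $\Delta_X$ depends only on $g$ and $p$, so here the information is carried by the Galois action. The group $\pi_X$, on the other hand, varies with $X$.

**Question 1.** Does $\pi_X$ alone determine the scheme $X$?

Tamagawa conjectured that it does. He proved the analogue for tame fundamental groups in genus zero ([Tamagawa1]). Following work of Raynaud and of Pop and Saïdi, he also proved that $\pi_X$ determines $X$ up to finitely many possibilities ([Tamagawa2]).

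A specialization of curves induces a surjection of fundamental groups. Yang's weak Hom-version conjecture predicts that a surjection between the groups of two curves of the same type exists only if there is a specialization. A curve over $k$ has no proper specialization, so one is led to a stronger question.

**Question 2.** Let $X,Y$ be proper hyperbolic curves over $k$ of the same genus. If $\pi_X$ surjects onto $\pi_Y$, are $X$ and $Y$ isomorphic as schemes?

Yang established the analogous statement for pointed curves of genus zero and of type $(1,1)$; see [Yang] and the references there. I know of no answer in the literature to either question for proper curves. The main result of this paper is the following (cf. Theorem 3.4).

**Theorem 1 (A Hom-Version of the Anabelian Conjecture over $\overline{\mathbb F}_p$).** *Let $X,Y$ be proper hyperbolic curves over $k$ of the same genus, and let*
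$$\alpha:\pi_X\twoheadrightarrow\pi_Y$$
*be a continuous surjection. Then $\alpha$ is an isomorphism. It is induced by a unique commutative diagram of schemes*
$$\begin{array}{ccc}\tilde X&\xrightarrow{\ \sim\ }&\tilde Y\\ \downarrow&&\downarrow\\ X&\xrightarrow{\ \sim\ }&Y\end{array}$$
*whose vertical arrows are the universal coverings.*

As a consequence, a curve is characterized by finitely many groups that fail to occur over it (cf. Corollary 3.5).

**Theorem 2.** *Let $X$ be a proper hyperbolic curve of genus $g$ over $k$. There are finite groups $G_1,\dots,G_n$ with the following property. Let $Y$ be a proper smooth curve of genus $g$ over any algebraically closed field $k'$ of characteristic $p$. Then $Y\simeq X\times_kk'$ for some embedding $k\to k'$ if and only if no $G_i$ is a quotient of $\pi_Y$.*

Let us explain the proof. The surjection $\alpha$ identifies the prime-to-$p$ torsion of the two Jacobians. It sends a point of a Raynaud theta divisor of $X$ to a point of which some $p$-power multiple lies on a theta divisor of $Y$. The multiplier is unknown, and there is no converse implication. We deal with this in two ways. We twist by a general representation of $\pi_Y$, which puts the translates of the theta divisors of $Y$ in general position. We also pass to a covering whose Jacobian has few distinct Frobenius eigenvalues, so that there are few possible multipliers. A counting argument then compares fields of definition on the two sides, and shows that all corresponding Artin $L$-functions have the same zeros up to roots of unity. A converse theorem for such data forces powers of the two Frobenius elements to commute. At that point the theorem of Saïdi and Tamagawa applies.

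Two ideas are taken from Bogomolov, Korotiaev and Tschinkel [BKT], who study a curve inside the abstract group of points of its Jacobian. One is to compare eigenvalues by combining a tower of finite fields with results of Corvaja and Zannier. The other is to make two Frobenius elements commute by excluding automorphisms supported at finitely many primes. The use of theta divisors in this subject is due to Raynaud.

In §1 we construct the theta divisors. In §2 we compare fields of definition and Frobenius eigenvalues. In §3 we prove the main results. Two statements that require perverse sheaves, Propositions 4.1 and 4.2, are assumed in §2 and §3 and proved in §4.

## §1. Theta Divisors of Representations

Throughout §§1–3, $X,Y,\alpha$ are as in Theorem 1, and $J_X,J_Y$ are the Jacobians. The groups $\Delta_X,\Delta_Y$ are isomorphic and topologically finitely generated. Hence $\alpha$ induces an isomorphism between them, by which we identify both with one group $\Delta$. An open subgroup of $\pi_Y$ and its inverse image in $\pi_X$ define *corresponding coverings* $Y',X'$. These again satisfy the hypotheses of Theorem 1.

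For an abelian variety $A$, let $A(k)'$ be the group of points of order prime to $p$. We often identify a divisor with its support. We say that $q$ is *large* if $\mathbb F_q$ contains a suitable finite field. We shall use the following elementary estimate. If $\beta$ is an algebraic integer that is not a root of unity, and $\lambda$ is a fixed finite place, then
$$v_\lambda(\beta^n-1)\le v_\lambda(n)+O(1).\tag{1}$$
In particular, for a prime $r\ne p$, the $p$-primary part of $A(\mathbb F_{q^{r^j}})$ is bounded independently of $j$.

Let $\mathrm{Fr}$ be the absolute Frobenius of $X$ or $Y$, and put $B=\mathrm{Fr}_*\mathcal O/\mathcal O$. This bundle has rank $p-1$ and slope $g-1$. The Harder–Narasimhan quotients of $\mathrm{Fr}^*B$ are $\Omega,\dots,\Omega^{\otimes(p-1)}$ ([Raynaud1], §4), and $B$ is stable ([Joshi]). For a bundle $E$ of degree zero, set
$$\Theta_E=\{L\in\operatorname{Pic}^0\mid H^0(B\otimes E\otimes L)\ne0\}.$$
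This is the zero locus of a section, possibly zero, of an ample line bundle.

A continuous finite-dimensional representation $V$ of the fundamental group over $k$ defines a bundle $E_V$ of degree zero. The bundles so obtained are those periodic under $\mathrm{Fr}^*$ ([LS]). In rank one they are the points of order prime to $p$ of the Jacobian. Thus $\alpha$ gives an isomorphism
$$\psi:J_X(k)'\xrightarrow{\sim}J_Y(k)',\qquad E_{\alpha^*\chi}\mapsto E_\chi .$$

**Lemma 1.1.** *Let $V$ be a representation of $\pi_Y$ and $x\in\Theta_{E_{\alpha^*V}}\cap J_X(k)'$. Then $p^i\psi(x)\in\Theta_{\mathrm{Fr}^{i*}E_V}$ for some $i\ge0$.*

*Proof.* Let $W$ be a representation of $\pi=\pi_X$ or $\pi_Y$, defined over $\mathbb F_{p^m}$. By Artin–Schreier theory, $H^1(\pi,W)$ is the part of $H^1(E_W)$ on which $\mathrm{Fr}^m$ is bijective. The kernel of $H^1(E_W)\to H^1(\mathrm{Fr}^*E_W)$ is $H^0(B\otimes E_W)$. Hence
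$$\dim H^1(\pi,W)\le h^1(E_W)=(g-1)\dim W+\dim W^\pi,$$
with equality if and only if $H^0(B\otimes\mathrm{Fr}^{i*}E_W)=0$ for all $i\ge0$. Inflation along $\alpha$ is injective on $H^1$, so equality for $W$ implies equality for $\alpha^*W$. Apply the contrapositive to $W=V\otimes\chi$, where $E_\chi=\psi(x)$. ∎

**Definition 1.2.** A closed subset $D\subset J_Y$ is *sparse* if the sets $(D-a_0)\cap\dots\cap(D-a_g)$, for distinct $a_0,\dots,a_g\in J_Y(k)$, are finite of bounded cardinality.

A sparse subset contains no translate of a nonzero abelian subvariety.

**Proposition 1.3 (Existence of Sparse Theta Divisors).** *There is a representation $V$ of $\pi_Y$ such that $\Theta_{\mathrm{Fr}^{i*}E_V}$ is sparse for every $i\ge0$.*

*Proof.* Put $s=g(g+1)+1$ and $v=(g+1)s$, and take $n>v^2(p-1)^2(g-1)$. Let $\mathcal M$ be the smooth irreducible moduli space of stable bundles of rank $n$ and degree zero on $Y$.

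The stack of pairs $F\subset E$ of a given type has dimension $n^2(g-1)+\chi(F^\vee\otimes E/F)$. So for $E$ in a dense open subset $\mathcal U_0\subset\mathcal M$, every subsheaf of rank $\rho$ has degree at most $-\rho(g-1)+\rho^2(g-1)/n$ (cf. [Lange]). By the choice of $n$, every subsheaf of rank at most $v(p-1)$ then has slope at most $1-g$.

Fix distinct $z_1,\dots,z_v\in J_Y(k)$. We claim that
$$Z=\{E\in\mathcal U_0\mid z_1,\dots,z_v\in\Theta_E\}$$
has codimension at least $v$.

The bundles $F_i=(B\otimes z_i)^\vee$ are stable of slope $1-g$. They are pairwise non-isomorphic. Indeed, if $B\otimes z\simeq B$, then determinants give $z^{p-1}\simeq\mathcal O$, and the filtration of $\mathrm{Fr}^*B$ gives $z^p\simeq\mathcal O$. For $E\in Z$ there are nonzero maps $s_i:F_i\to E$. By Serre duality there are also nonzero maps $t_i:E\to F_i\otimes\Omega$.

The image of $\bigoplus F_i\to E$ has slope at most $1-g$. Its kernel is therefore a sum of some of the $F_i$, hence zero. Consequently the elements
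$$\omega_i=(s_i\otimes1)\circ t_i\in H^0(\mathcal End(E)\otimes\Omega)$$
are linearly independent. Stratify $Z$ by smooth subvarieties on which every $h^0(B\otimes E\otimes z_i)$ is constant. The section $s_i$ extends along any tangent vector $\xi\in H^1(\mathcal End(E))$ to a stratum. Hence $\langle\xi,\omega_i\rangle=0$ for all $i$, which proves the claim.

Now consider tuples $(E,a_0,\dots,a_g,b_1,\dots,b_s)$ with $E\in\mathcal U_0$, such that the $v$ sums $a_i+b_j$ are distinct and lie in $\Theta_E$. By the claim, they form a variety of dimension at most
$$\dim\mathcal M-v+g(g+1+s)=\dim\mathcal M-1 .$$
So for $E$ in a dense open subset $\mathcal U$ there is no such tuple. For these $E$ the set $\Theta_E$ is sparse: from any $s(g+1)^2$ points of $\bigcap(\Theta_E-a_i)$ one could choose $b_1,\dots,b_s$ successively with distinct sums.

It remains to find a periodic orbit inside $\mathcal U$, which we do as in [DM]. The rational map $\Phi:E\mapsto\mathrm{Fr}^*E$ on $\mathcal M$ is dominant ([Osserman], Appendix). Shrink $\mathcal U$ so that $\mathrm{Fr}^*E$ is stable for $E\in\mathcal U$. Descend everything to a finite field, with Frobenius $\varphi$. By Hrushovski's theorem ([Varshavsky]), the graph of a dominant rational self-map meets the graph of $\varphi^m$ for large $m$. So $\Phi(E)=\varphi^m(E)$ for some $E\in\mathcal U(k)$. Then $\Phi^i(E)=\varphi^{mi}(E)\in\mathcal U$ for all $i$, and $E$ is periodic. ∎

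**Definition 1.4.** An ample divisor $D$ on an abelian variety is *primitive* if $[N]^{-1}D$ is irreducible for every $N\ge1$. These inverse images are then also primitive.

**Lemma 1.5.** *Let $D$ be an irreducible ample divisor on an abelian variety $A$ of dimension at least $2$.*

(i) *There are a primitive divisor $D_1$ and an integer $N_0\ge1$ with $N_0D_1=D$.*

(ii) *$D$ meets $A(k)'$.*

*Proof.* (i) A general complete intersection curve in $D$ meets the smooth locus of $D$ and lies in no translate of a proper abelian subvariety. The fundamental group of its normalization therefore has open image in $\pi_1(A)$. Hence the number of components of $[N]^{-1}D$ is bounded. Choose $N_0$ maximizing this number, and let $D_1$ be a component. It is ample, since the components are translates of one another.

(ii) Descend $D_1$ to $\mathbb F_q$ and take a prime $r\ne p$. Let $p^b$ kill the $p$-primary parts of all the groups $A(\mathbb F_{q^{r^j}})$. By the Lang–Weil estimate, $[p^b]^{-1}D_1$ has a point $x$ in one of these groups. Then $N_0p^bx\in D\cap A(k)'$. ∎

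**Proposition 1.6.** *Assume that $J_X$ is not ordinary. There are a primitive divisor $D\subset J_X$, an integer $N_0\ge1$, and sparse subsets $D_1,\dots,D_m\subset J_Y$ with the following property. If $x\in D(k)$ and $N_0x\in J_X(k)'$, then $p^i\psi(N_0x)\in D_h$ for some $i\geq 0$ and some $h$.*

*Proof.* Take $V$ as in Proposition 1.3. Let the $D_h$ be the finitely many sets $\Theta_{\mathrm{Fr}^{i*}E_V}$, and put $Z=\Theta_{E_{\alpha^*V}}$. By Lemmas 1.1 and 1.5(i), it suffices to show that $Z$ contains an irreducible ample divisor.

We use Boxall's theorem [Boxall]. If a closed subset of an abelian variety over $k$ contains no translate of a nonzero abelian subvariety, then only finitely many of its points have order supported on a given finite set of primes.

Suppose that $x+A\subset Z$, with $x\in J_X(k)'$ and $A\ne0$ an abelian subvariety. Fix a prime $l\ne p$, and apply Lemma 1.1 to the points $x+a$ with $a\in A$ of $l$-power order. This gives points of $\bigcup D_h$ whose orders are unbounded and supported on a finite set of primes, a contradiction.

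In particular, $Z$ is an ample divisor. Each component is the inverse image of an irreducible ample divisor on a quotient $J_X/A$. If $A\ne0$, that divisor has no point of order prime to $p$, by the previous paragraph. Lemma 1.5(ii) then forces $J_X/A$ to be an ordinary elliptic curve. If this happened for every component, ampleness of $Z$ would give a finite homomorphism from $J_X$ to a product of ordinary elliptic curves. This is excluded, so some component is ample. ∎

## §2. Fields of Definition and Frobenius Eigenvalues

**Proposition 2.1 (Comparison of Fields of Definition).** *Assume that $J_X$ is not ordinary and has at most $2e$ distinct Frobenius eigenvalues over some finite field, where $e$ is an integer with $g>48(e+1)$. Then for large $q$ there are $N,c\ge1$ such that, for infinitely many $n$,*
$$NJ_X(\mathbb F_{q^n})\subset J_X(k)'\quad\text{and}\quad\psi\bigl(NJ_X(\mathbb F_{q^n})\bigr)\subset J_Y(\mathbb F_{q^{cn}}).$$

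*Proof.* By Bertrand's postulate there is a prime $r\ne p$ with $2(e+1)<r<8(e+1)$. Thus $6r<g$. Take $D,N_0,D_h$ as in Proposition 1.6. Let $X,Y,D$, the $D_h$, and the points of $J_X[r]$ be defined over $\mathbb F_q$. Choose $n_0$ prime to $r$ with $n_0\ge8gr\,\phi(n_0)$, where $\phi$ is Euler's function, and put
$$Q_j=q^{n_0r^j}.$$

Let $p^b$ kill the $p$-primary parts of all the groups $J_X(\mathbb F_{Q_j})$. Set $N=N_0p^b$ and $D^*=[p^b]^{-1}D$. On these groups the homomorphism $\psi_N(x)=\psi(Nx)$ is defined, and
$$x\in D^*(\mathbb F_{Q_j})\ \Longrightarrow\ p^i\psi_N(x)\in D_h\ \text{ for some }i,h.\tag{2}$$
Let $k_j$ be the smallest extension of $\mathbb F_q$ over which all points of $\psi_N(J_X(\mathbb F_{Q_j}))$ are rational.

By Proposition 4.1, there is a dense open subset $U\subset J_X^r$ such that $\bigcap_i(D^*-y_i)$ is irreducible of dimension $g-r$ for $(y_i)\in U$. Let $j$ be large, write $Q=Q_j$, and let $\varphi$ be the $Q$-Frobenius. Call $y\in J_X(\mathbb F_{Q^r})$ *general* if $(y,\varphi y,\dots,\varphi^{r-1}y)\in U$. All implied constants below are independent of $j$ and $y$.

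**Claim 2.2.** *If $y$ is general and has order at most $Q$, then $\psi_N(y)$ has degree less than $2r$ over $k_j$.*

Indeed, $\bigcap_{i<r}(D^*-\varphi^iy)$ is defined over $\mathbb F_Q$, is geometrically irreducible, and has bounded degree. By Lang–Weil there are $\gg Q^{g-r}$ points $x\in J_X(\mathbb F_Q)$ with $x+y\in D^*$. To each of them attach, by (2), a triple
$$\bigl(h,\ p^i\psi_N(y),\ p^i\psi_N(x)\bigr).$$
The first two entries take $O(Q)$ values. The group $J_X(\mathbb F_Q)$ is killed by the value at $1$ of the minimal polynomial of $\varphi$, which is at most $(1+\sqrt Q)^{2e}$ in absolute value. Since $\psi_N(x)$ lies in the cyclic group generated by the third entry, that entry determines $x$ up to $O(Q^e)$ possibilities.

Put $H=\psi_N(J_X(\mathbb F_Q))$, so that $|H|\asymp Q^g$. Put $\kappa=r+e+1<3r/2$. We obtain an index $h$, a point $y'=p^i\psi_N(y)$, and a subset $\Sigma\subset H$ with
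$$\Sigma+y'\subset D_h,\qquad|\Sigma|\gg Q^{g-\kappa}.$$
The points $y'$ and $\psi_N(y)$ have the same field of definition. Suppose that $y'$ has $2r$ distinct conjugates $y'_1,\dots,y'_{2r}$ over $k_j$. Since $D_h$ and the points of $\Sigma$ are defined over $k_j$, we have $\Sigma+y'_t\subset D_h$ for all $t$.

We now use the counting argument of Kővári, Sós and Turán. As $g>6r$, there is an integer $w$ with $g/(2r)<w<2g/(3r)$. There are $|H||\Sigma|^w$ tuples $(a_1,\dots,a_w,u)\in H^{w+1}$ with all $a_i+u\in\Sigma$. For all but $O(|H||\Sigma|^{w-1})$ of them, the $2rw$ points $a_i+y'_t$ are distinct. So for some $(a_i)$ with this property, the number of $u$ that occur is
$$\gg|H|\,(|\Sigma|/|H|)^w\gg Q^{g-w\kappa},$$
which tends to infinity with $j$. All these $u$ lie in $\bigcap_{i,t}(D_h-a_i-y'_t)$. Since $2rw>g$, this contradicts sparseness. The claim follows.

**Claim 2.3.** *The degree $[k_{j+1}:k_j]$ is either equal to $r$ or prime to $r$.*

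Put $R=q^{r^j}$, so that $Q=R^{n_0}$, and let $\Psi$ be the $R^r$-Frobenius. Then $\Gamma=J_X(\mathbb F_{Q^r})$ is the kernel of $\Psi^{n_0}-1$. Writing $\Phi_d$ for the cyclotomic polynomials, we have
$$n_0\Gamma\subset\sum_{d\mid n_0}\ker\Phi_d(\Psi),\qquad|\ker\Phi_d(\Psi)|\le(1+R^{r/2})^{2g\phi(d)}\le Q^{1/4}.$$
Taking primary components, we see that every element of $\Gamma$ of prime power order has order at most $n_0Q^{1/4}\le Q^{1/3}$. Also, $\Gamma_0=J_X(\mathbb F_{R^r})$ has order at most $Q^{1/4}$.

Since $n_0$ is prime to $r$, the tuples $(z,\varphi z,\dots,\varphi^{r-1}z)$ with $z\in\Gamma_0$ are the $\mathbb F_R$-points of a twist of $J_X^r$ by a permutation of the factors. There are $\asymp R^{gr}$ of them, and any translate of $J_X^r\setminus U$ contains $O(R^{gr-1})$. So for each $y\in\Gamma$, the point $y+z$ is general for all but a proportion $O(1/R)$ of the $z\in\Gamma_0$.

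Let $\Gamma_1$ (respectively, $\Gamma_2$) be the subgroup of those $y\in\Gamma$ for which the degree of $\psi_N(y)$ over $k_j$ divides $r$ (respectively, is prime to $r$). Suppose that both are proper subgroups. Choose $y_1\notin\Gamma_1$ and $y_2\notin\Gamma_2$ of prime power order. Choose $z_1,z_2\in\Gamma_0$ such that
$$u_1=z_1+\epsilon_1y_1,\qquad u_2=z_2+\epsilon_2y_2,\qquad u_1+u_2$$
are general for all $\epsilon_1,\epsilon_2\in\{0,1\}$. These points have order at most $Q$, so they lie in $\Gamma_1\cup\Gamma_2$ by Claim 2.2. Choose $\epsilon_i$ so that $u_i\notin\Gamma_i$. Then $u_1\in\Gamma_2$ and $u_2\in\Gamma_1$, so $u_1+u_2$ lies in neither subgroup. This contradiction proves Claim 2.3.

Finally, $J_X[r^j]\subset J_X(\mathbb F_{Q_j})$. By the Weil pairing on $J_Y$, the field $k_j$ contains the roots of unity of order $r^{j-v_r(N)}$. Hence $v_r([k_j:\mathbb F_q])\ge j-O(1)$. The second alternative of Claim 2.3 therefore occurs only finitely often. So $[k_j:\mathbb F_q]$ divides $cr^j$ for a constant $c$, and we may take $n=n_0r^j$. ∎

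Fix a prime $l_0\ne p$ and identifications $\overline{\mathbb Q}\subset\overline{\mathbb Q}_{l_0}\simeq\mathbb C$. From now on, representations of $\Delta$ are over $\overline{\mathbb Q}$ and have open kernel.

**Definition 2.4.** Let $\rho$ be a representation of $\Delta$ factoring through $G=\operatorname{Gal}(X'/X)$. Descend $X'$ and the action of $G$ to $\mathbb F_q$, where $q=p^f$. Define $S_X(\rho)$ to be the multiset of the classes of $\beta^{1/f}$ modulo roots of unity, where $\beta$ runs over the Frobenius eigenvalues on
$$H^1(X,\rho)=\operatorname{Hom}_G(V_{l_0}J_{X'},\rho\otimes\overline{\mathbb Q}_{l_0}).$$
It does not depend on the choices made.

We shall use a theorem of Corvaja and Zannier ([CZ], Corollary 1). If $\beta,\gamma$ are multiplicatively independent integers of a number field, then the ideal generated by $\beta^n-1$ and $\gamma^n-1$ satisfies
$$\log\operatorname{Norm}(\beta^n-1,\gamma^n-1)=o(n).\tag{3}$$

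**Theorem 2.5 (Comparison of Frobenius Eigenvalues).** *We have $S_X(\rho)=S_Y(\rho)$ for every representation $\rho$ of $\Delta$.*

*Proof.* We may assume that $\rho$ is irreducible. By [Raynaud2], every proper hyperbolic curve has a non-ordinary étale Galois covering of degree prime to $p$. So we may choose a finite quotient $G$ of $\Delta$ through which $\rho$ factors, with corresponding coverings $X',Y'$, such that $X'$ is not ordinary. We may also require that $G$ surject onto the Heisenberg group of order $l^3$, for a large prime $l$.

The proportion of commuting pairs in $G$ is then at most $2/l$, so $G$ has at most $2|G|/l$ irreducible representations $\tau$. By Cauchy–Schwarz, $\sum\dim\tau\le|G|\sqrt{2/l}$. The number of distinct Frobenius eigenvalues of $J_{X'}$ is at most
$$\sum_\tau\dim H^1(X,\tau)=(2g-2)\sum_\tau\dim\tau+2,$$
while $X'$ has genus $(g-1)|G|+1$. So Proposition 2.1 applies to $X',Y'$ when $l$ is large.

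Let $\mathcal B,\mathcal B'$ be the multisets of eigenvalues of the $q$-Frobenius on $H^1(X,\rho)$ and $H^1(Y,\rho)$. Take $q$ so large that no ratio of two distinct eigenvalues is a root of unity. Let $L$ be a number field that contains the eigenvalues and splits $G$.

Let $N,c,n$ be as in Proposition 2.1, and let $\lambda$ be a place of $L$ over a prime $l'\nmid pcN|G|$. The $l'$-primary part of $J_{X'}(\mathbb F_{q^n})$ embeds $G$-equivariantly in that of $J_{Y'}(\mathbb F_{q^{cn}})$. Tensor with $\mathcal O_\lambda$ and compare the lengths of the $\rho$-isotypic parts. This gives
$$\sum_{\beta\in\mathcal B}v_\lambda(\beta^n-1)\le\sum_{\gamma\in\mathcal B'}v_\lambda(\gamma^{cn}-1).$$

Suppose that some $\beta$ has greater multiplicity in $\mathcal B$ than in $\mathcal B'$. If $\lambda$ divides $\beta^n-1$, then $v_\lambda(\beta^{cn}-1)=v_\lambda(\beta^n-1)$, because $\lambda\nmid c$. Hence
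$$v_\lambda(\beta^n-1)\le\sum_{\gamma\in\mathcal B',\ \gamma\ne\beta}\min\{v_\lambda(\beta^n-1),\,v_\lambda(\gamma^{cn}-1)\}.$$
For $\gamma\ne\beta$ the numbers $\beta,\gamma^c$ are multiplicatively independent, since $|\beta|=|\gamma|=\sqrt q$ and $\beta/\gamma$ is not a root of unity. Sum over $\lambda$, using (3), and using (1) at the excluded places. We get $\log|\operatorname{Norm}(\beta^n-1)|=o(n)$ for infinitely many $n$. This is absurd, as all conjugates of $\beta$ have absolute value $\sqrt q$.

So $\mathcal B\subset\mathcal B'$ as multisets. They have the same cardinality, hence are equal. ∎

## §3. Frobenius Eigenvalues and Anabelian Geometry

We use two standard facts. First, $\Delta$ has trivial centre. Second, an automorphism of the scheme $X$ that acts trivially on $\Delta^{\rm ab}$ is the identity. Indeed, it is $k$-linear by the Weil pairing, and $\operatorname{Aut}_k(X)$ acts faithfully on each $T_lJ_X$, $l\ne p$.

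**Lemma 3.1.** *Let $w_1,\dots,w_t\in\operatorname{Out}(\Delta)$ be distinct. There is an irreducible representation $\rho$ of $\Delta$ such that the $\rho\circ w_i$ are pairwise non-isomorphic.*

*Proof.* Lift the $w_i$ to automorphisms. Choose a characteristic open subgroup $\Delta'$ such that they remain distinct in $\operatorname{Out}(G)$, where $G=\Delta/\Delta'$. The group $G$ acts faithfully on the pro-$l$ abelianization $T$ of $\Delta'$, for $l\neq p$. So an automorphism of $\Delta$ that acts trivially on $T$ acts trivially on $G$. The operators $w_i\sigma$ on $T$, for $\sigma\in G$, are therefore distinct. Choose a character $\eta$ of $T$ of finite order whose transforms under these operators are distinct. Then $\rho=\operatorname{Ind}_{\Delta'}^\Delta\eta$ has the required properties, by Mackey's criterion. ∎

**Proposition 3.2.** *Assume that $J_X$ has a nonzero ordinary quotient. Let $\mathcal G\subset\operatorname{Out}(\Delta)$ be a topologically finitely generated closed subgroup that preserves $S_X$. Then $\mathcal G$ has an open abelian subgroup.*

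*Proof.* For $l\ne p$, let $\mathcal G_l\subset\mathrm{GL}_{2g}(\mathbb Z_l)$ be the image of $\mathcal G$ acting on the pro-$l$ abelianization of $\Delta$. Let $\mathcal K_m$ be the kernel of $\mathcal G\to\prod_{l\nmid pm}\mathcal G_l$. For $w\in\mathcal K_m$ and a character $\chi$ of order prime to $m$, we have
$$S_X((\rho\circ w)\otimes\chi)=S_X(\rho\otimes\chi).$$
By Proposition 4.2 and Lemma 3.1, the order of $\mathcal K_m$ is bounded independently of $m$. So $\bigcup_m\mathcal K_m$ is finite. After passing to an open subgroup, we may assume that
$$\mathcal G\to\prod_{l>l_1}\mathcal G_l\quad\text{is injective for every }l_1.\tag{4}$$

By [LP], Theorem 0.2, there is a constant $C$, depending only on $g$, such that each subgroup of $\mathrm{GL}_{2g}(\mathbb F_l)$ has normal subgroups $\Gamma_3\subset\Gamma_2\subset\Gamma_1$ as follows. The index of $\Gamma_1$ is at most $C$. The quotient $\Gamma_1/\Gamma_2$ is a product of simple groups of Lie type in characteristic $l$. The quotient $\Gamma_2/\Gamma_3$ is abelian, and $\Gamma_3$ is an $l$-group.

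By (4), a nonabelian composition factor of $\mathcal G$ occurs in $\mathcal G_l$ for some $l$ exceeding its order. Its order is therefore at most $C$. Hence $\Gamma_1=\Gamma_2$ for the reduction of $\mathcal G_l$ whenever $l>C$.

Let $\mathcal G'$ be the intersection of the open subgroups of $\mathcal G$ of index at most $C$. It is open, by finite generation. Its closed commutator subgroup has pro-$l$ image in $\mathcal G_l$ for each $l>C$, so by (4) it is the product of these images. Each factor acts trivially at all larger primes, and so is trivial by (4). ∎

**Proposition 3.3.** *Assume that $J_X$ has a nonzero ordinary quotient. Then the outer isomorphism $\Delta_X\simeq\Delta_Y$ defined by $\alpha$ is induced by a unique isomorphism of schemes $X\simeq Y$.*

*Proof.* Choose models $X_0,Y_0$ over $\mathbb F_q$, with Frobenius elements $\varphi_X,\varphi_Y\in\operatorname{Out}(\Delta)$. Galois conjugate coverings have the same Frobenius eigenvalues. So $\varphi_X$ preserves $S_X$ and $\varphi_Y$ preserves $S_Y$. By Theorem 2.5 and Proposition 3.2, they commute after $q$ is enlarged.

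Since $\Delta$ has trivial centre,
$$\Pi_{X_0}=\operatorname{Aut}(\Delta)\times_{\operatorname{Out}(\Delta)}G_{\mathbb F_q}.$$
Hence a lift of $\varphi_Y$ extends to an automorphism of $\Pi_{X_0}$. By the theorem of Saïdi and Tamagawa, $\varphi_Y$ is induced by an automorphism of $X$ lying over one of $X_0$. As $\operatorname{Aut}(X_0)$ is finite, some power $\varphi_Y^a$, $a\geq1$, is the image of an element $\gamma\in G_{\mathbb F_q}$ under the outer action attached to $X_0$.

The actions on $H^2(\Delta,\mathbb Z/n)$, for $n$ prime to $p$, show that $\gamma$ raises every root of unity to the power $q^a$. Thus $\varphi_Y^a=\varphi_X^a$. The identification $\Delta_X=\Delta_Y$ therefore extends to an isomorphism of the groups $\Pi$ over $\mathbb F_{q^a}$. A second application of the theorem gives the isomorphism $X\simeq Y$. Uniqueness follows from the fact recalled above. ∎

**Theorem 3.4.** *The surjection $\alpha$ is an isomorphism, and there is a unique $\alpha$-equivariant isomorphism of schemes $\tilde X\simeq\tilde Y$.*

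*Proof.* By [Raynaud1], Théorème 4.3.1, some cyclic étale covering of $X$ of degree prime to $p$ has a Jacobian with a nonzero ordinary quotient. So Proposition 3.3 applies to a cofinal system of corresponding Galois coverings $X',Y'$. By uniqueness, the resulting isomorphism $X'\simeq Y'$ is equivariant for $\operatorname{Gal}(X'/X)=\operatorname{Gal}(Y'/Y)$.

The equivariant isomorphisms $X'\simeq Y'$ thus form an inverse system of nonempty profinite sets. A point of the limit is an equivariant isomorphism from the covering of $X$ defined by $\ker\alpha$ onto $\tilde Y$. Since $\tilde Y$ is simply connected, $\ker\alpha=1$.

Two such isomorphisms differ by an automorphism of $\tilde X$ commuting with $\pi_X$. On each finite covering $X'$ this automorphism acts trivially on $\Delta_{X'}^{\rm ab}$, so it is the identity. ∎

This proves Theorem 1. The next statement is a reformulation of Theorem 2.

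**Corollary 3.5.** *Let $M_g$ be the coarse moduli scheme over $\mathbb F_p$, and let $[X]$ be the closed point defined by $X$. There are finite groups $G_1,\dots,G_n$ such that $[X]$ is the only point of $M_g$ whose fundamental group has none of the $G_i$ as a quotient.*

*Proof.* For a finite group $G$, the set $U_G\subset M_g$ of points whose fundamental group surjects onto $G$ is open ([Stevenson]). Let $Z$ be the complement of the union of the $U_G$, for all $G$ that are not quotients of $\pi_X$.

A closed point of $Z$ comes from a curve $Y$ over $k$ such that every finite quotient of $\pi_Y$ is a quotient of $\pi_X$. Since $\pi_X$ is topologically finitely generated, passage to the limit gives a surjection $\pi_X\to\pi_Y$. By Theorem 3.4, $[Y]=[X]$. Hence $Z=\{[X]\}$. As $M_g$ is noetherian, finitely many $G$ suffice. ∎

**Remark 3.6.** The proof needs many torsion points on the theta divisors of $X$, and so needs $X$ to be defined over $\overline{\mathbb F}_p$. It does not treat a source curve with transcendental moduli. It also gives no bound for the groups $G_i$.

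## §4. Convolution on Abelian Varieties

This section does not involve $\alpha$. Let $A$ be an abelian variety over $k$. We consider complexes of $\overline{\mathbb Q}_{l_0}$-sheaves of geometric origin, so the decomposition theorem applies. Write $*$ for convolution. A perverse sheaf is *negligible* if all its simple constituents have Euler characteristic zero. We use the following results.

**(P1)** ([Weissauer1], [KW].) Every simple perverse sheaf has the form $\mathcal L\otimes u^*\bar R[d]$. Here $\mathcal L$ is a local system of rank one, $u:A\to\bar A$ is the quotient by an abelian subvariety of dimension $d\ge0$, and $\bar R$ is simple and not negligible. The perverse cohomology of a convolution of two perverse sheaves is negligible in all nonzero degrees.

**(P2)** ([KW]; [FFK], Chapter 3.) Let $M$ be a semisimple perverse sheaf, pure of weight zero, on a model of $A$ over $\mathbb F_q$. Modulo negligible objects, $M$ generates under convolution the category of representations of a reductive group. Over $k$ it generates that of a normal subgroup. Let $K\supset K^{\rm geo}$ be maximal compact subgroups of these groups. A representation $\tau$ of $K$ corresponds to a perverse sheaf $M_\tau$, pure of weight zero and without negligible constituents. Write $t_\tau$ for its trace function.

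Let $Q=q^n$. Call a character $\chi$ of $A(\mathbb F_Q)$ *admissible* if $H^i(A,M\otimes\mathcal L_\chi)=0$ for $i\ne0$, where $\mathcal L_\chi$ is the Lang sheaf. The same vanishing then holds for every $M_\tau$. There is a conjugacy class $\theta_\chi$ in $K$ such that $\tau(\theta_\chi)$ has the eigenvalues of Frobenius on $H^0(A,M_\tau\otimes\mathcal L_\chi)$. In particular,
$$\operatorname{tr}\tau(\theta_\chi)=\sum_{y\in A(\mathbb F_Q)}\chi(y)\,t_\tau(y).\tag{5}$$

**Proposition 4.1 (Irreducibility of Intersections).** *Let $D$ be a primitive divisor on an abelian variety $A$ of dimension $g$, and let $2\le r<g$. Then $\bigcap_i(D-y_i)$ is irreducible of dimension $g-r$ for $(y_i)$ in a dense open subset of $A^r$.*

*Proof.* First let $r=2$. Let $D^\nu$ be the normalization of $D$, and $\sigma:D^\nu\times D^\nu\to A$ the difference map, which is surjective. Its generic fibre is normal, so it suffices to show that this fibre is geometrically connected.

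Suppose not. Then $\sigma_*\overline{\mathbb Q}_{l_0}$ has, on a dense open set, a nontrivial irreducible constituent with finite monodromy. Let $R$ be the simple perverse sheaf extending it. Let $P,P^-$ be the intersection complexes of $D,-D$. The lowest cohomology sheaf of $P*P^-$ is $\sigma_*\overline{\mathbb Q}_{l_0}$, in degree $2-2g$. So $R[g-2]$ is a summand of $P*P^-$.

Write $R=\mathcal L\otimes u^*\bar R[d]$ as in (P1). We may take $\mathcal L$ of finite order. Since $g>2$, (P1) gives $d>0$. If $d=g$, then $\mathcal L$ is nontrivial but becomes trivial on $D^\nu$, contrary to primitivity. So $0<d<g$.

The fibres of $u|_D$ have dimension $d-1$, except along a proper closed subset $Z\subset D$, where they have dimension $d$. Moreover, $P|_Z$ lies in perverse degrees at most $-1$. Hence $Ru_*(P\otimes\mathcal L^{-1})$ lies in perverse degrees at most $d-1$. By duality it lies in degrees at least $1-d$. The same holds for $P^-$. The convolution of these two direct images has the summand $\bar R[d+g-2]$. By (P1), $d+g-2\le2(d-1)$, which contradicts $d<g$.

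For general $r$, consider the map from $D^r$ to the quotient of $A^r$ by the diagonal. Its fibre square is
$$\{(a,x_1,\dots,x_r)\mid x_i\in D\cap(D+a)\}.$$
The part over the finite stabilizer of $D$ has dimension $r(g-1)<g+r(g-2)$. Over any other $a$, the fibre has dimension $r(g-2)$, and it is irreducible for general $a$. So the fibre square has dimension
$$g+r(g-2)=2\dim D^r-(r-1)g,$$
and has exactly one component of that dimension. The map is therefore dominant, with geometrically irreducible generic fibre. ∎

**Proposition 4.2 (Recovering a Representation from Its Twists).** *Assume that $J_X$ has a nonzero ordinary quotient. There is a constant $C$, depending only on $X$, with the following property. For every $m\ge1$ and every irreducible representation $\rho_1$ of $\Delta_X$, at most $C$ irreducible representations $\rho_2$ of the same dimension satisfy*
$$S_X(\rho_1\otimes\chi)=S_X(\rho_2\otimes\chi)$$
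*for all characters $\chi$ of $\Delta_X$ of order prime to $m$.*

We need three lemmas. From now on $A$ is a simple ordinary quotient of $J_X$, of dimension $a>0$. In Lemmas 4.3–4.5, $M$ is as in (P2), and all characters of sufficiently large order are assumed admissible. Put $Q=q^n$.

**Lemma 4.3.** *For fixed $m$, there are characters $\chi_n$ of $A(\mathbb F_Q)$ whose orders $N_n$ are prime to $pm$ and satisfy $N_n=Q^{a-o(1)}$. Let $O_n$ be the set of generators of $\langle\chi_n\rangle$. If $\tau$ is irreducible and $M_\tau$ has infinite support, then*
$$\max_{x\in A(\mathbb F_Q)}\Bigl|\frac1{|O_n|}\sum_{\chi\in O_n}\chi(x)\operatorname{tr}\tau(\theta_\chi)\Bigr|\longrightarrow0\qquad(n\to\infty).$$

*Proof.* Since $A$ is simple and ordinary, every power of Frobenius generates a field of degree $2a$. So its eigenvalues $\beta_1,\dots,\beta_{2a}$ are pairwise multiplicatively independent. For all but finitely many places $\lambda$ of their splitting field,
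$$A(\mathbb F_Q)\otimes\mathcal O_\lambda\simeq\bigoplus_i\mathcal O_\lambda/(\beta_i^n-1).$$
At such a place, the order of $A(\mathbb F_Q)$ divided by its exponent has valuation at most $\sum_{i<j}\min\{v_\lambda(\beta_i^n-1),v_\lambda(\beta_j^n-1)\}$. The first assertion follows from (3), together with (1) at the remaining places and at those dividing $pm$.

The average of $\chi(y)$ over $O_n$ is $\mu(o)/\phi(o)$, where $o$ is the order of $\chi_n(y)$ and $\mu$ is the Möbius function. The absolute values of these averages, summed over $y$, give
$$\frac{|A(\mathbb F_Q)|}{N_n}\sum_{o\mid N_n}|\mu(o)|=Q^{o(1)}.$$
The stalks of $M_\tau$ lie in degrees at most $-1$, so $|t_\tau|=O(Q^{-1/2})$. By (5), the maximum in the statement is at most $Q^{-1/2+o(1)}$. ∎

If $L$ is a Galois number field whose discriminant divides $m$, then $O_n$ is a single orbit of $\operatorname{Gal}(\overline{\mathbb Q}/L)$.

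**Lemma 4.4.** *Suppose that $\tau$ has finite image and that $M_\tau$ has finite support, killed by $m$. Then for infinitely many $n$ we have $\tau(\theta_\chi)=1$ for all $\chi\in O_n$.*

*Proof.* By (5), $\operatorname{tr}\tau(\theta_\chi)=\sum\gamma_i^n$, where the $\gamma_i$ are the $\dim\tau$ eigenvalues of the $q$-Frobenius on $H^0(A,M_\tau)$. They have absolute value $1$, so this sum tends to $\dim\tau$ along a sequence of $n$. As $\tau$ has finite image, the assertion follows. ∎

Results like the next one appear in [Weissauer2] and [FFK]. The use of Galois conjugation follows Katz's argument for the multiplicative group [Katz].

**Lemma 4.5.** *Assume that the Frobenius eigenvalues on the stalks of $M$ are algebraic. Then $\tau(K^{\rm geo})$ is finite if and only if $M_\tau$ has finite support.*

*Proof.* One implication holds because $A(k)$ is a torsion group. For the other, we may enlarge $q$ and assume that $M_\tau$ is geometrically simple. Then $\tau(K)$ normalizes a finite irreducible group, so it is finite modulo scalars. A power of $\det\tau$ is geometrically trivial. It therefore corresponds to a constant twist, by an algebraic number, of the skyscraper sheaf at $0$. Replacing $M$ by a suitable constant twist of $M_\tau$, we may assume that $K$ is finite. We must show that every $M_\tau$ then has finite support.

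The representations with finite support are those of a quotient $K/K'$. By [Deligne], Théorème 3.1, a sheaf with algebraic Frobenius eigenvalues has all its traces in one number field. So there is a Galois number field $L$ containing the values of all the $t_\tau$ and of all characters of $K$. Take $m$ sufficiently divisible.

By (5) and Galois conjugation, $\operatorname{tr}\tau(\theta_\chi)$ is constant on $O_n$. It lies in a finite set. So, by Lemma 4.3, it vanishes for large $n$ whenever $\tau$ is irreducible and nontrivial on $K'$. By Lemma 4.4, we may also assume that $\theta_\chi\subset K'$. The regular character of $K$ then takes the value $|K/K'|$ at $\theta_\chi$. Its only nonzero value is $|K|$, so $K'=1$. ∎

*Proof of Proposition 4.2.* Let $f:X\to A$ be the composite of an Albanese embedding with the quotient map. It is a finite morphism. Let $\rho_1,\rho_2$ be as in the statement. Descend $f$, and the $\rho_i$ as local systems with finite monodromy, to $\mathbb F_q$. Put
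$$M_i=f_*\rho_i[1](1/2),\qquad M=M_1\oplus M_2 .$$
Characters of large order are admissible, since $\pi_X\to\pi_1(A)$ has open image. Let $\tau_i$ be the representation attached to $M_i$. It has dimension $d=(2g-2)\dim\rho_1>0$. The eigenvalues of $\tau_i(\theta_\chi)$ are those of Frobenius on $H^1(X,\rho_i\otimes f^*\mathcal L_\chi)$, divided by $\sqrt Q$.

Let $K_1$ be the identity component of $K^{\rm geo}$, and $Z$ its centralizer in $K$. The group $K/K_1Z$ is finite. Let $L$ be a Galois number field containing $\sqrt q$ and the traces of the $\rho_i$. Enlarge $m$ so that it is divisible by the discriminant of $L$. By Lemmas 4.4 and 4.5, after enlarging $m$ again and restricting $n$ to an infinite set, we may assume that $\theta_\chi\subset K_1Z$ for $\chi\in O_n$.

By hypothesis, the eigenvalues $\beta_i$ of $\tau_1(\theta_{\chi_n})$ and $\beta_i'$ of $\tau_2(\theta_{\chi_n})$ can be numbered so that each $\beta_i'/\beta_i$ is a root of unity. This root of unity has degree at most $d^2[L:\mathbb Q]$ over $\mathbb Q(\mu_{N_n})$. Hence there is an integer $b\ge1$, independent of $n$, such that
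$$\beta_i'^{\,b}=\chi_n(x_i)\,\beta_i^b\qquad(1\le i\le d)$$
for some $x_i\in A(\mathbb F_Q)$. By Galois conjugation over $L$, the same relations hold for every $\chi\in O_n$, with the same points $x_i$.

Let $\nu_n$ be the conjugation-invariant probability measure on $K\times(S^1)^d$ obtained by averaging $(\theta_\chi,\chi(x_1),\dots,\chi(x_d))$ over $O_n$. Let $\nu$ be a weak limit of a subsequence. By Lemmas 4.3 and 4.5,
$$\int\operatorname{tr}\tau(h)\,\xi_1^{e_1}\cdots\xi_d^{e_d}\,d\nu(h,\xi)=0$$
for all integers $e_i$ and all irreducible $\tau$ that are nontrivial on $K_1$. By the Peter–Weyl theorem, $\nu$ is invariant under translation by $K_1$. Its support therefore contains a set $zK_1\times\{\xi\}$ with $z\in Z$. So for every $h\in K_1$, the eigenvalues of $\tau_1(zh)$ and $\tau_2(zh)$ can be numbered so that $\beta_i'^{\,b}=\xi_i\beta_i^b$.

Let $h$ run over a maximal torus of $K_1$. There are finitely many numberings, so one of them works on the whole torus. Thus $\tau_1$ and $\tau_2$ have the same weights, and their restrictions to $K_1$ are isomorphic.

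The nonzero space $\operatorname{Hom}_{K_1}(\tau_1,\tau_2)$ is a representation of $K/K_1$. By Lemma 4.5 it corresponds over $k$ to a sum of skyscraper sheaves. Hence, for some $x\in A(k)$, the translate $t_{x*}M_1$ and $M_2$ have a common simple constituent that is not negligible.

The point $x$ lies in a finite set $T$ depending only on $f$. Indeed, if $a\ge2$, then $x$ stabilizes the curve $f(X)$, whose stabilizer is finite because $A$ is simple. If $a=1$, the common constituent is not lisse, so $x$ is a difference of two branch points of the separable part of $f$.

By adjunction, $\rho_2$ is generically a quotient of $f^*t_{x*}f_*\rho_1$. This sheaf has generic rank at most $\deg(X/f(X))\cdot\dim\rho_1$. So there are at most $C=|T|\deg(X/f(X))$ possibilities for $\rho_2$. ∎
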